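\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[round]{natbib}
\usepackage[shortlabels]{enumitem}
\usepackage[width=6.25in,height=9.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\allowdisplaybreaks

\title{Optimal Skorokhod Embeddings for Random Walks:\\
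the Exact Exponent and the Minimal Variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A random walk is usually embedded in a Brownian motion $W$ by repeating one
stopping rule. For a non-Gaussian walk the stopping times $T_n$ then fluctuate
on the scale $n^{1/2}$, the error $W_{T_n}-W_n$ is of order $n^{1/4+o(1)}$, and
Root's rule is the best one to repeat. In this paper we optimise over all
sequences of stopping times that embed the walk. Suppose that the step
distribution has all moments, and that the first one to differ from the Gaussian
moment has order $2r+1$ or $2r+2$. We prove that the best almost sure exponent of
$T_n-n$ is exactly $1/(2+(r-1)2^{r+1})$. Among minimal embeddings, the best
exponent of $W_{T_n}-W_n$ is half of this: $1/4$, $1/20$, $1/68$, $1/196,\dots$
Stopping times can therefore break the $n^{1/4}$ barrier, but minimal ones never
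reach the Koml\'os--Major--Tusn\'ady rate for a non-Gaussian walk. Finally, for
every step distribution with a finite fourth moment, we find the least asymptotic
variance of $T_n$. It is an explicit function of the third and fourth moments,
and in general Root's rule does not attain it.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $W$ be a Brownian motion started at $0$ on a filtered probability space
$(\Omega,\F,\{\F_t\},\pb)$ satisfying the usual conditions, and let $\mu$ be a
distribution on $\R$ with mean $0$ and variance $1$. A stopping time $\tau$ with
$W_\tau\sim\mu$ is called a Skorokhod embedding of $\mu$. \citet{Sk65} introduced
such stopping times in order to compare a random walk with a Brownian motion. For
that purpose the problem to be solved is the following:
\begin{equation}\tag{SEP}\label{eq:SEP}
\begin{gathered}
\textit{Find finite stopping times } 0=T_0\le T_1\le T_2\le\cdots
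\textit{ such that the}\\
\textit{increments } X_k=W_{T_k}-W_{T_{k-1}}
\textit{ are independent with distribution }\mu .
\end{gathered}
\end{equation}
We call a solution an \emph{embedding of the walk}, and $T_n$ its \emph{clock}.
As in Skorokhod's construction, $\F_0$ may carry auxiliary random variables. The
closer the clock stays to $n$, the better the walk $S_n=W_{T_n}$ is approximated
by $W_n$.

The classical solution repeats a single stopping rule, so that the durations
$\tau_k=T_k-T_{k-1}$ are independent and identically distributed. When $\mu$ has
a finite fourth moment, \citet{St67} obtained in this way
\begin{equation}\label{eq:strassen}
S_n-W_n=O\big((n\log\log n)^{1/4}(\log n)^{1/2}\big)\quad\text{a.s.},
\end{equation}
and he asked whether a smaller error forces $\mu$ to be Gaussian (see
\citealp[Ch.\,2]{CR81}). \citet{Ki69} showed that \eqref{eq:strassen} is exact
for a repeated rule, with a constant proportional to $(\Var\tau_1)^{1/4}$. The
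rule of least variance is therefore the one to repeat. \citet{Ki72} conjectured
that this is the barrier rule of \citet{Ro69}, and \citet{Ro76} proved it.

Root's solution has since been studied from many sides; see \citet{Ob04} for a
survey. \citet{CW13} and \citet{GOR15} construct it from an obstacle problem, and
\citet{BCH17} derive it from optimal transport. \citet{COT19} treat several
marginals. \citet{Wa20} removes the convex ordering of the marginals and proves
optimality among minimal embeddings. These works prescribe the distribution of
each $W_{T_k}$, whereas \eqref{eq:SEP} prescribes the law of the whole sequence.

The approximation of random walks took another road. \citet{CR75} improved on
\eqref{eq:strassen} by quantile couplings when further moments of $\mu$ are
Gaussian. Then \citet{KMT75,KMT76} obtained the error $O(\log n)$ for every $\mu$
with an exponential moment. Neither construction uses stopping times, and the
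exponent $1/4$ has generally been regarded as the limit of Skorokhod's method.

\emph{In this paper we determine how well \eqref{eq:SEP} can be solved.} To our
knowledge this question has been considered only when $X_k$ is independent of
$\F_{T_{k-1}}$. Problem \eqref{eq:SEP} asks for less: $X_k$ has to be independent
of $X_1,\dots,X_{k-1}$, but it may depend on the clock. For example, let
\begin{equation}\label{eq:threepoint}
\mu=\tfrac16\delta_{-\sqrt3}+\tfrac23\delta_0+\tfrac16\delta_{\sqrt3}.
\end{equation}
A zero step can be made in no time. We may thus make zero steps a little more
often when the clock is ahead, and a little less often when it is behind. The
walk does not reveal the clock, so there is hope of doing this without changing
the law of the walk.

It turns out that the moments of $\mu$ decide how much can be gained. Suppose that
$\mu$ has all moments and is not Gaussian. Let $p\ge3$ be the order of the first
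moment in which it differs from $N(0,1)$, and put
\begin{equation}\label{eq:gamma}
r=\Big\lfloor\frac{p-1}{2}\Big\rfloor,\qquad
\gamma_r=\frac{1}{2+(r-1)\,2^{\,r+1}} .
\end{equation}
We show that the best almost sure order of $T_n-n$ is $n^{\gamma_r+o(1)}$
(Theorem~\ref{thm:clock}). For the error $S_n-W_n$ one has to exclude wasteful
stopping times, and we use the criterion of \citet{Mo72}.

\begin{defn}[Minimal embedding]\label{def:minimal}
A stopping time $T$ is minimal if every stopping time $T'\le T$ with
$W_{T'}\sim W_T$ equals $T$ a.s. An embedding of the walk is minimal if every
$T_n$ is minimal.
\end{defn}

Among minimal embeddings, the best order of $S_n-W_n$ is $n^{\gamma_r/2+o(1)}$
(Theorem~\ref{thm:strong}). The first values are as follows.
\begin{center}
\begin{tabular}{l|cccc}
$p$ & $3,4$ & $5,6$ & $7,8$ & $9,10$\\ \hline
exponent of $T_n-n$ & $1/2$ & $1/10$ & $1/34$ & $1/98$\\
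exponent of $S_n-W_n$ & $1/4$ & $1/20$ & $1/68$ & $1/196$
\end{tabular}
\end{center}
For \eqref{eq:threepoint} we have $p=6$, so the exponent $1/4$ drops to $1/20$.
Hence Strassen's question has a negative answer even within Skorokhod's method.
On the other hand, a minimal embedding with error $n^{o(1)}$ does force $\mu$ to
be Gaussian.

We also solve Kiefer's variance problem for the whole walk. Write $\mu_3$ and
$\mu_4$ for the third and fourth moments of $\mu$, and assume only that
$\mu_4<\infty$. Then the least possible value of $\lim_n\E(T_n-n)^2/n$ is
\begin{equation}\label{eq:sigmastar}
\sigma_*^2=\frac{\mu_3^2}{9}+\left(\sqrt{\mu_4-\mu_3^2-1}
-\sqrt{\tfrac23\mu_4-\tfrac49\mu_3^2}\,\right)^{2},
\end{equation}
and it is attained (Theorem~\ref{thm:variance}). Apart from an explicit
exceptional case, it is strictly smaller than the variance of Root's stopping
time.

Both the upper and the lower bounds come from the conditional moments of the
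clock given the walk. Wald's identities tie the drift of the $j$-th moment to the
noise of the lower ones. Thus the $j$-th moment can be kept bounded only at the
price of noise in the $(j-1)$-th. The size of the noise is squared at each level,
which explains the power of $2$ in \eqref{eq:gamma}. Wald's identities were used
for a related rigidity question, the independence of $\tau$ and $W_\tau$, by
\citet{DRVY02}. The idea of steering a process with private information while
leaving its own law unchanged is familiar from the insider models of
\citet{Ky85} and \citet{Ba92}.

The paper is organised as follows. Section~\ref{sec:prelim} collects facts about
minimal embeddings and about Skorokhod's randomised intervals. In
Section~\ref{sec:construction} we construct embeddings whose clock follows a
prescribed additive functional of the walk. Section~\ref{sec:optimality} shows
that the resulting exponent is optimal. Section~\ref{sec:minimality} treats the
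error $S_n-W_n$ and the role of minimality. In Section~\ref{sec:variance} we find
the minimal variance.

\section{Preliminaries: Wald's identities and interval schemes}
\label{sec:prelim}

Throughout, $X$ has distribution $\mu$, and
\[
D_n=T_n-n,\qquad \G_n=\sigma(X_1,\dots,X_n),\qquad q(x)=x^2-\mu_3x-1 .
\]
Note that $\E q(X)=\E[Xq(X)]=0$. We write $\LL$ for the space of random variables
with finite moments of all orders.

By \citet[Thm.\,3]{Mo72}, a stopping time $T$ with $W_T$ centred is minimal if and
only if $\{W_{t\wedge T}\}$ is uniformly integrable. Since $S_n$ has variance $n$,
an embedding of the walk is therefore minimal if and only if $\E T_n=n$ for all
$n$. In that case $S$ is a martingale in the filtration $\{\F_{T_n}\}$. We shall
use the following consequence of the square function inequality \citep{Bu73}: for
martingale differences $\xi_i$ and $m\ge2$,
\begin{equation}\label{eq:burk}
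\Big\|\sum\nolimits_i\xi_i\Big\|_m\le
C_m\Big(\sum\nolimits_i\|\xi_i\|_m^2\Big)^{1/2}.
\end{equation}

The heat polynomials $h_m$ are defined by
\begin{equation}\label{eq:heat}
e^{\theta x-\theta^2t/2}=\sum_{m\ge0}\theta^mh_m(x,t).
\end{equation}
Thus $2h_2=x^2-t$, $6h_3=x^3-3xt$ and $24h_4=x^4-6x^2t+3t^2$. Each $h_m(W_t,t)$ is
a martingale. The polynomial $h_m(\cdot,1)$ has degree $m$, and for $m\ge1$ its
mean under $N(0,1)$ is zero. Hence $p$ is the least $m\ge1$ with
$\E h_m(X,1)\ne0$. It is finite for every non-Gaussian $\mu$ with all moments,
because $N(0,1)$ is determined by its moments.

All our constructions use exit times from random intervals. For
$z=(z^-,z^+)\in(0,\infty)^2$, let $\Gamma_z$ be the joint law of the position and
the time at which $W$ leaves $(-z^-,z^+)$. For $z=0$ let
$\Gamma_z=\delta_{(0,0)}$.

\begin{defn}[Interval scheme]
An interval scheme is a sequence $(Z_k,X_k,\tau_k)_{k\ge1}$, adapted to some
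filtration $\{\HH_k\}_{k\ge0}$, such that the conditional law of $(X_k,\tau_k)$
given $\HH_{k-1}$ and $Z_k$ is $\Gamma_{Z_k}$.
\end{defn}

The law of an interval scheme can always be realised by stopping times. At time
$T_{k-1}$, use an auxiliary uniform variable to draw $Z_k$ from its conditional
law given $(Z_i,X_i,\tau_i)_{i<k}$. Then wait until $W-W_{T_{k-1}}$ leaves
$(-Z_k^-,Z_k^+)$. Since $\E\tau_k=\E[Z_k^-Z_k^+]=\E X_k^2$, \emph{an interval
scheme whose $X_k$ are independent with distribution $\mu$ gives a minimal
embedding of the walk}. Mixtures of interval schemes are again interval schemes.
So are concatenations of independent schemes, and interleavings of them according
to an independent sequence.

We need the version of Skorokhod's rule due to \citet{Ha68}; see also
\citet[Lem.\,14.4]{Ka02}. Let $Z$ have the distribution
\begin{equation}\label{eq:hall}
\nu(\dif z)=\mu(\{0\})\,\delta_0(\dif z)+\frac{z^-+z^+}{\E X^+}\,
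\mu(-\dif z^-)\,\mu(\dif z^+)\,\ind_{z^-,z^+>0},
\end{equation}
and let $(X,\tau)$ have the conditional law $\Gamma_Z$. Then $X\sim\mu$. We call
$(Z,X,\tau)$ the \emph{basic step}. Applying \eqref{eq:hall} to conditional
distributions shows that every martingale difference sequence is, in law, the
$X$-component of an interval scheme.

The next lemma says that a centred perturbation of $\mu$ can be produced by
perturbing $\nu$. For a function $\psi$ with $\psi(X)\in\LL$, define
$\mathcal R\psi(0)=\psi(0)$ and
\[
\mathcal R\psi(z)=\psi(-z^-)+\psi(z^+)-\frac{\E[X^+\psi(X)]}{\E X^+}
\qquad\text{for }z\neq0 .
\]
The operator $\mathcal R$ is linear, and $\mathcal R1=1$.

\begin{lem}\label{lem:R}
Suppose that $X,\psi(X)\in\LL$. Then $\tau$ and $\mathcal R\psi(Z)$ belong to
$\LL$, and $\E[h_m(X,\tau)\,|\,Z]=0$ for all $m\ge1$. If $\E[X\psi(X)]=0$, then
$\E[\mathcal R\psi(Z)\,|\,X]=\psi(X)$.
\end{lem}

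\begin{proof}
On $\{Z\ne0\}$, the distributions of $-Z^-$ and $Z^+$ have densities at most
$1+|x|/\E X^+$ with respect to $\mu$. By the Cauchy--Schwarz inequality, $Z^\pm$
and $\mathcal R\psi(Z)$ are in $\LL$. So is $\tau$, because
$\E[\tau^m|Z]\le C_m(Z^-+Z^+)^{2m}$. The identity for $h_m$ is optional stopping
at the exit time from a bounded interval.

Given $X=x>0$, we have $Z^+=x$, and $Z^-$ has the distribution
$y\,\mu(-\dif y)/\E X^+$ on $(0,\infty)$. Hence
\[
\E[\psi(-Z^-)\,|\,X=x]=\frac{\E[X^-\psi(X)]}{\E X^+}
=\frac{\E[X^+\psi(X)]}{\E X^+},
\]
which proves the last claim for $x>0$. The case $x<0$ is symmetric, and $X=0$ if
and only if $Z=0$.
\end{proof}

\section{Existence and construction of embeddings with a prescribed clock}
\label{sec:construction}

In this section $\mu$ has all moments. We fix an integer $r\ge2$ and a polynomial
$\varphi$ such that
\begin{equation}\label{eq:assumption}
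\E h_m\big(X,\varphi(X)\big)=0\quad\text{for }1\le m\le2r,\qquad
e_\varphi:=\E\big[q(X)\big(X^2-\varphi(X)\big)\big]\ne0,
\end{equation}
and we write $\gamma=\gamma_r$. Our aim is an embedding whose clock stays close to
$\sum_{i\le n}\varphi(X_i)$. The main case is $\varphi\equiv1$; another choice is
needed in Section~\ref{sec:variance}.

We first embed a fixed large number $n$ of steps. Fix $\delta\in(0,1)$ and an
integer $K\ge\max\{r,4/\delta\}$, and put
\begin{equation}\label{eq:parameters}
\kappa=n^\delta,\qquad\lambda=n^\gamma\kappa^2,\qquad\ell=\lambda\kappa,
\qquad\eta=\kappa^{-1/3}.
\end{equation}
Constants $C$ and $C_m$ may depend on $\mu,\varphi,r,\delta,K$, but not on $n$.

The plan is to follow the \emph{offset}
\begin{equation}\label{eq:offset}
H_k=H_0+\sum_{i\le k}\big(\tau_i-\varphi(X_i)\big),
\end{equation}
where $H_0$ is an auxiliary variable with a smooth density $f$ of width $\ell$. We
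shall choose the intervals so that the joint density of the walk and $H_k$ stays
close to $\Phi_k(\partial)f$. Here $\partial$ is differentiation, and $\Phi_k$ is
a polynomial depending on $X_1,\dots,X_k$. A translation by $v$ acts on densities
as $e^{-v\partial}$. We therefore begin with formal power series in a variable
$s$, which stands for $\partial$, and a variable $\theta$ with
\[
s=\theta^2/2 .
\]
Expectations of formal series are taken coefficient by coefficient. The
coefficient of $s^j$ in a series $a$ is denoted by $a_j$.

\begin{lem}\label{lem:step}
Let $\Phi,a,b,c$ be real polynomials in $s$ of degree at most $K$. Suppose that
$\Psi(s;X)=a(s)+b(s)X+c(s)q(X)$ satisfies
\begin{equation}\label{eq:wald}
\E\big[e^{\theta X-s\varphi(X)}\,\Psi(s;X)\big]=\Phi(s)+O(\theta^{2K+2}).
\end{equation}
Then there is a polynomial $g(s;z)=\sum_{j\le K}g_j(z)s^j$ such that, for the
basic step,
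\begin{equation}\label{eq:g}
\E\big[g(s;Z)\,e^{-s(\tau-\varphi(X))}\,\big|\,X\big]=\Psi(s;X)+O(s^{K+1}),
\qquad\E\,g(s;Z)=\Phi(s).
\end{equation}
Moreover $g_0=\Phi(0)+c_0\,\mathcal Rq$. Each $g_j(Z)$ is a linear combination,
with coefficients $a_i,b_i,c_i$ for $i\le j$, of elements of $\LL$ that do not
depend on $\Phi,a,b,c$.
\end{lem}

\begin{proof}
We define $g_j$ recursively. Let $g^{<j}=\sum_{i<j}g_is^i$ and
\[
N_j(s;X)=\Psi(s;X)-\E\big[g^{<j}(s;Z)\,e^{-s(\tau-\varphi(X))}\,\big|\,X\big].
\]
Let $\psi_j(X)$ be the coefficient of $s^j$ in $N_j$, and put
$g_j=\mathcal R\psi_j$. This recursion is linear, and it stays in $\LL$ by
Lemma~\ref{lem:R}. This gives the last assertion. The terms of order $1$ and
$\theta$ in \eqref{eq:wald} give $a_0=\Phi(0)$ and $b_0=0$, whence the formula for
$g_0$.

By Lemma~\ref{lem:R}, $\E[e^{\theta X-s\tau}|Z]=1$ as a formal series. Together
with \eqref{eq:wald}, this yields
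\begin{equation}\label{eq:Nj}
\E\big[e^{\theta X-s\varphi(X)}N_j(s;X)\big]
=\Phi(s)-\E\,g^{<j}(s;Z)+O(\theta^{2K+2}).
\end{equation}
We claim that $N_j=O(s^j)$ for $0\le j\le K+1$. This is trivial for $j=0$. Suppose
that it holds for some $j\le K$. Then the left side of \eqref{eq:Nj} equals
\[
s^j\big(\E\psi_j(X)+\theta\,\E[X\psi_j(X)]\big)+O(\theta^{2j+2}).
\]
The right side has no term in $\theta^{2j+1}$, so $\E[X\psi_j(X)]=0$. By
Lemma~\ref{lem:R}, $\E[g_j(Z)|X]=\psi_j(X)$, and hence $N_{j+1}=O(s^{j+1})$.

The claim for $j=K+1$ is the first identity in \eqref{eq:g}. Substituting it in
\eqref{eq:Nj} gives the second.
\end{proof}

Next we show that \eqref{eq:wald} can be iterated $n$ times without leaving the
set
\[
\mathcal U=\Big\{\sum\nolimits_{j\le K}y_js^j:\ |y_0-1|\le\tfrac12,\quad
|y_j|\le\lambda^j\ \text{ for }1\le j\le K\Big\}.
\]
This is where the exponent $\gamma$ arises.

\begin{lem}\label{lem:control}
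Let $X_1,X_2,\dots$ be independent with distribution $\mu$, and let $n$ be large.
There are $\G_k$-measurable polynomials $\Phi_k$ of degree at most $K$, with
$\Phi_0=1$, which have the following properties. Put
$\vartheta=\min\{k:\Phi_k\notin\mathcal U\}$.
\begin{enumerate}[i)]
\item On $\{\vartheta>k\}$ we have $\Phi_{k+1}=a+bX_{k+1}+c\,q(X_{k+1})$, where
$a,b,c$ are $\G_k$-measurable, satisfy \eqref{eq:wald} with $\Phi=\Phi_k$, and
obey
\[
|a_j|+|b_j|+|c_j|\le C\lambda^j,\qquad|c_0|\le C/\kappa .
\]
\item $\pb[\vartheta\le n]\le n^{-2}$ and $\E|\Phi_n(0)-1|\le C/\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
We first solve \eqref{eq:wald} for $b$ and $c$. By \eqref{eq:assumption}, there
are formal series $A_i,B_i$ in $s$ such that
\begin{align*}
\E\big[e^{\theta X-s\varphi(X)}\big]&=1+s^{r+1}A_0+\theta\,s^rB_0,\\
\E\big[X\,e^{\theta X-s\varphi(X)}\big]&=sA_1+\theta\,(1+sB_1),\\
\E\big[q(X)\,e^{\theta X-s\varphi(X)}\big]&=s\,(e_\varphi+sA_2)+\theta\,sB_2 .
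\end{align*}
Separating odd and even powers of $\theta$, we see that \eqref{eq:wald} follows
from
\begin{align*}
s^rB_0\,a+(1+sB_1)\,b+sB_2\,c&=0,\\
(1+s^{r+1}A_0)\,a+sA_1\,b+s(e_\varphi+sA_2)\,c&=\Phi .
\end{align*}
Solve the first equation for $b$ and substitute in the second. Since
$e_\varphi\ne0$, for every $a$ with $a_0=\Phi(0)$ we obtain a solution of the form
\begin{equation}\label{eq:bc}
c=F_1\cdot\frac{\Phi-a}{s}+s^rF_2\,a,\qquad b=sF_3\,c+s^rF_4\,a,
\end{equation}
where $F_1,\dots,F_4$ are fixed formal series in $s$. Truncating $b$ and $c$ at
degree $K$ does not affect \eqref{eq:wald}.

We now choose $a$ so as to pull each coefficient of positive order towards zero.
Define noise levels $\omega_j$ and rates $\rho_j$ by
\begin{gather*}
\omega_j=\frac{(\kappa^2\lambda^{1-r})^{2^{r-j}}}{\lambda\kappa^2}
\quad(0\le j\le r),\qquad\omega_j=\lambda^{-r}\quad(j\ge r),\\
\rho_0=0,\qquad\rho_j=\kappa^2\omega_j^2\quad(j\ge1).
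\end{gather*}
Since $\kappa^2\lambda^{1-r}\le1$, the sequence $\omega_j$ is non-decreasing and
$\rho_j\le1$. Direct substitution gives
\begin{equation}\label{eq:rates}
\lambda\rho_{j+1}\le\omega_j\quad(j\ge0),\qquad
\sqrt n\,\omega_0=\kappa^{\,2^{r+1}-2-1/\gamma}\le1/\kappa ,
\end{equation}
with equality in the first relation for $j<r$.

For $\Phi=\sum y_js^j$ put $a_j=(1-\rho_j)y_j$. Define $b,c$ by \eqref{eq:bc},
truncated at degree $K$. Let $\Phi\in\mathcal U$. By \eqref{eq:rates}, the
coefficient of $s^i$ in $(\Phi-a)/s$ is at most
$\rho_{i+1}\lambda^{i+1}\le\omega_i\lambda^i$ in absolute value. The coefficient
of $s^j$ in $s^rF_2a$, or in $s^rF_4a$, vanishes for $j<r$. For $j\ge r$ it is at
most $C\lambda^{j-r}=C\omega_j\lambda^j$. Since $\omega_i\lambda^i$ is increasing,
\begin{equation}\label{eq:noise}
|b_j|+|c_j|\le C\omega_j\lambda^j,\qquad0\le j\le K .
\end{equation}

Define $\Phi_k=\sum_jy_j(k)s^j$ by $\Phi_0=1$ and
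\[
y_j(k+1)=(1-\rho_j)\,y_j(k)+\xi_j(k+1),\qquad
\xi_j(k+1)=\ind_{\vartheta>k}\big(b_jX_{k+1}+c_j\,q(X_{k+1})\big),
\]
where $b,c$ are computed from $\Phi_k$. Then i) holds. The $\xi_j(k)$ are
martingale differences, with $\|\xi_j(k)\|_m\le C_m\omega_j\lambda^j$ by
\eqref{eq:noise}. Since $\rho_jy_j(0)=0$,
\[
y_j(k)-y_j(0)=\sum_{i\le k}(1-\rho_j)^{k-i}\,\xi_j(i).
\]
For $k\le n$, \eqref{eq:burk} and \eqref{eq:rates} give
\[
\|y_j(k)-y_j(0)\|_m\le C_m\,\omega_j\lambda^j
\min\big\{\rho_j^{-1/2},\,n^{1/2}\big\}\le C_m\lambda^j/\kappa .
\]
The case $j=0$ is the second part of ii). Markov's inequality gives
$\pb[\vartheta\le n]\le C_m\,n\,\kappa^{-m}$, and the first part follows on taking
$m$ large.
\end{proof}

We now turn these formal series into a probability measure. Under $\pb^0$, let
$(Z_k,X_k,\tau_k)_{k\le n}$ be independent basic steps. Let $H_0$ be independent
of them, with density
\[
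f(t)=\frac{1}{\pi\ell\cosh(t/\ell)} .
\]
The derivatives of $1/\cosh$ are $1/\cosh$ times polynomials in $\tanh$, so
\begin{equation}\label{eq:fderiv}
|f^{(j)}|\le C\ell^{-j}f,\qquad 0\le j\le K+1 .
\end{equation}
Let $\HH_k$ be generated by $H_0$ and the first $k$ steps, and define $H_k$ by
\eqref{eq:offset}.

Call $(w_k)_{k\le n}$ a \emph{system of weights} if each $w_k$ is measurable with
respect to $\HH_{k-1}\vee\sigma(Z_k)$, and
\[
\E^0[w_k\,|\,\HH_{k-1}]=1,\qquad|w_k-1|\le\eta .
\]
We then write $\Lambda_k=w_1\cdots w_k$, $\Q=\Lambda_n\pb^0$ and
$L_k=\E^0[\Lambda_k|\G_k]$. The weights change only the way in which the intervals
are drawn, so we still have an interval scheme under $\Q$. The density of
$(X_1,\dots,X_n)$ under $\Q$ with respect to $\mu^{\otimes n}$ is $L_n$.

\begin{lem}\label{lem:approx}
For large $n$ there is a system of weights such that
\[
\E^0|L_n-1|\le\eta^2,\qquad
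\Q\Big[\max_{0\le k\le n}|H_k|>\ell\kappa\Big]\le\eta .
\]
\end{lem}

\begin{proof}
Take $\Phi_k$ and $\vartheta$ from Lemma~\ref{lem:control}, and put
$f_k=\Phi_k(\partial)f$. On $\{\vartheta\le k\}$ let $w_{k+1}=1$. Now fix a value
of $(X_1,\dots,X_k)$ for which $\vartheta>k$. By \eqref{eq:fderiv} and
$\lambda/\ell=1/\kappa$, for large $n$ we have
\begin{equation}\label{eq:fk}
f/4\le f_k\le2f .
\end{equation}
Let $g$ be given by Lemma~\ref{lem:step} for the transition from $\Phi_k$ to
$\Phi_{k+1}$. Then $\|g_j(Z)\|_m\le C_m\lambda^j$ and
$\|g_0(Z)-y_0(k)\|_m\le C_m/\kappa$. Define
\[
w(t,z)=\frac{1}{f_k(t)}\sum_{j\le K}g_j(z)f^{(j)}(t).
\]
The second identity in \eqref{eq:g} says that $\int w(t,z)\,\nu(\dif z)=1$ for all
$t$. By \eqref{eq:fderiv} and \eqref{eq:fk},
\[
|w(t,z)-1|\le\Delta(z):=C\sum_{j\le K}\ell^{-j}|g_j(z)-y_j(k)|,\qquad
\|\Delta(Z)\|_m\le C_m/\kappa .
\]
We truncate $w$ by setting
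\[
\widetilde w=1+(w-1)\ind_{\Delta\le\eta/2}
-\int(w-1)\ind_{\Delta\le\eta/2}\,\dif\nu .
\]
Then $|\widetilde w-1|\le\eta$ and $\int\widetilde w\,\dif\nu=1$. Taking $m$
large, we also have, uniformly in $t$,
\begin{equation}\label{eq:trunc}
\int|\widetilde w-w|\,\dif\nu\le2\,\E\big[\Delta(Z);\,\Delta(Z)>\eta/2\big]
\le C_m\,\eta^{1-m}\kappa^{-m}\le n^{-4}.
\end{equation}
Put $w_{k+1}=\widetilde w(H_k,Z_{k+1})$. This defines a system of weights.

Let $u_k$ be the density of $(X_1,\dots,X_k,H_k)$ under $\Q$ with respect to
$\mu^{\otimes k}\otimes\dif t$, regarded as a $\G_k$-measurable function of $t$.
Write $v=\tau-\varphi(X)$ for the basic step, and define
\[
(\mathcal Tu)(x,t)=\E\big[u(t-v)\,\widetilde w(t-v,Z)\,\big|\,X=x\big].
\]
On $\{\vartheta>k\}$ we have $u_{k+1}=(\mathcal Tu_k)(X_{k+1},\cdot)$. Since
$\widetilde w\ge0$ and $\int\widetilde w\,\dif\nu=1$, the operator $\mathcal T$ is
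a contraction from $L^1(\dif t)$ to $L^1(\mu\otimes\dif t)$.

We compare $\mathcal Tf_k$ with $f_{k+1}$ in $L^1(\mu\otimes\dif t)$. By
\eqref{eq:fk} and \eqref{eq:trunc}, replacing $\widetilde w$ by $w$ costs at most
$2n^{-4}$. After this replacement $\mathcal Tf_k$ becomes
\[
\sum_{j\le K}\E\big[g_j(Z)f^{(j)}(t-v)\,\big|\,X\big].
\]
Expand $f^{(j)}(t-v)$ in powers of $v$ up to the power $K-j$. By the first
identity in \eqref{eq:g}, the main terms add up to $f_{k+1}(t)$. The remainders
have total norm at most
\[
\sum_{j\le K}\E\big[|g_j(Z)|\,|v|^{K+1-j}\big]\,\|f^{(K+1)}\|_{L^1}
\le C\lambda^K\ell^{-K-1}\le C\kappa^{-K}\le Cn^{-4}.
\]
Hence $\mathcal E_k=\E^0\big[\ind_{\vartheta\ge k}\|u_k-f_k\|_{L^1}\big]$
satisfies $\mathcal E_0=0$ and $\mathcal E_{k+1}\le\mathcal E_k+n^{-3}$. So
$\mathcal E_k\le n^{-2}$ for all $k\le n$.

Now $\int u_n\,\dif t=L_n$ and $\int f_n\,\dif t=\Phi_n(0)$. By
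Lemma~\ref{lem:control},
\[
\E^0|L_n-1|=2\,\E^0(1-L_n)^+\le2\,\pb^0[\vartheta<n]+2\,\mathcal E_n
+2\,\E^0|\Phi_n(0)-1|\le C/\kappa .
\]
It follows that $\Q[\vartheta\le n]\le C/\kappa$. Finally, by \eqref{eq:fk},
\[
\Q\big[|H_k|>\ell\kappa,\ \vartheta>k\big]\le\mathcal E_k
+2\int_{|t|>\ell\kappa}f(t)\,\dif t\le n^{-2}+Ce^{-\kappa}.
\]
Summing over $k\le n$ shows that $\Q[\max_k|H_k|>\ell\kappa]\le C/\kappa$. For
large $n$ we have $C/\kappa\le\eta^2\le\eta$.
\end{proof}

Under $\Q$ the steps are only approximately independent. The next lemma makes them
exactly so, by mixing in a second scheme that supplies the missing mass.

\begin{lem}\label{lem:exact}
Suppose that a system of weights satisfies $\E^0|L_n-1|\le\eta^2$. Then there is
an interval scheme of $n$ steps, with law $\pb$, such that
$(X_1,\dots,X_n)\sim\mu^{\otimes n}$ and
\[
\pb[A]\le\Q[A]+4\eta
\]
for every event $A$ determined by $(X_k,\tau_k)_{k\le n}$.
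\end{lem}

\begin{proof}
Under $\pb^0$, the steps after the $k$-th are independent of $\HH_k$. Hence
$\E^0[\Lambda_k|\G_n]=L_k$, the process $L$ is a $\{\G_k\}$-martingale, and
$L_k\le(1+\eta)L_{k-1}$. Since $X_k$ is centred given $\HH_{k-1}$ and $Z_k$,
\begin{equation}\label{eq:orth}
\E^0[X_kL_k\,|\,\G_{k-1}]=\E^0[X_k\Lambda_k\,|\,\G_{k-1}]=0 .
\end{equation}
Let $\varsigma=\min\{k:L_k>1+\eta\}\wedge n$ and $\chi=(1+\eta)^{-2}$. Then
$\chi L_{k\wedge\varsigma}\le1$.

Our first scheme is $\Q'=\Lambda_\varsigma\pb^0$. Under it the walk has density
$L_\varsigma$ with respect to $\mu^{\otimes n}$. Next,
\[
N_k=\frac{1-\chi L_{k\wedge\varsigma}}{1-\chi}
\]
is a non-negative martingale of mean one, and $\E^0[X_kN_k|\G_{k-1}]=0$ by
\eqref{eq:orth}. So the $X_k$ are martingale differences under
$N_n\,\mu^{\otimes n}$. By Section~\ref{sec:prelim}, this is the law of the
$X$-component of an interval scheme $\Q''$. Under the mixture
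$\pb=\chi\Q'+(1-\chi)\Q''$, the walk has density
$\chi L_\varsigma+(1-\chi)N_n=1$, as required.

Doob's inequality gives $\pb^0[\varsigma<n]\le\E^0|L_n-1|/\eta\le\eta$. Hence
$\Q'[\varsigma<n]=\Q[\varsigma<n]\le\eta+\eta^2$. The measures $\Q$ and $\Q'$
agree on $\{\varsigma=n\}$, and $1-\chi\le2\eta$. The stated inequality follows.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:construction}
Suppose that $\mu$ has all moments, and that \eqref{eq:assumption} holds for a
polynomial $\varphi$ and an integer $r\ge2$. Then there is a minimal embedding of
the walk, given by an interval scheme, such that almost surely
\[
T_n-\sum_{i\le n}\varphi(X_i)=O\big(n^{\gamma_r+\eps}\big)
\qquad\text{for every }\eps>0 .
\]
\end{thm}

\begin{proof}
We have $T_k-\sum_{i\le k}\varphi(X_i)=H_k-H_0$. By Lemmas~\ref{lem:approx}
and~\ref{lem:exact}, for each $\delta$ and all large $n$ there is an interval
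scheme with $n$ independent steps of distribution $\mu$ such that
\begin{equation}\label{eq:block}
\pb\Big[\max_{k\le n}\Big|T_k-\sum_{i\le k}\varphi(X_i)\Big|
>2n^{\gamma+4\delta}\Big]\le5n^{-\delta/3}.
\end{equation}
Choose $\delta_j\to0$ so slowly that, for all large $j$, \eqref{eq:block} is
available for $n=2^j$ and $\delta=\delta_j$, with right side at most $j^{-2}$.
Concatenate independent copies of these schemes, using basic steps for the
finitely many remaining $j$. By the Borel--Cantelli lemma, the error made within
the $j$-th block is almost surely $O(2^{j(\gamma+\eps)})$ for every $\eps>0$.
Summing over the blocks completes the proof.
\end{proof}

\section{Optimality of the exponent}
\label{sec:optimality}

In this section $\mu$ has all moments and is not Gaussian. The numbers $p$, $r$
and $\gamma=\gamma_r$ are those of \eqref{eq:gamma}, so $r\ge1$ and
$p\in\{2r+1,2r+2\}$. We consider an arbitrary solution of \eqref{eq:SEP}, with no
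integrability or minimality assumption. Constants depend only on $\mu$.

For $\ell\ge1$, let $\zeta$ be the first step at which either the clock or the
Brownian path goes too far:
\[
\zeta=\min\Big\{k\ge1:\ |D_k|>\ell\quad\text{or}\quad
\max_{T_{k-1}\le t\le T_k}|W_t-S_{k-1}|>\sqrt\ell\,\Big\}.
\]

\begin{lem}\label{lem:lower}
For all $n\ge1$ and $1\le\ell\le\sqrt n$,
\[
\pb[\zeta>n]\le C\big(\ell^{1/\gamma}/n\big)^{2^{-r-1}}.
\]
\end{lem}

\begin{proof}
We follow the conditional moments of the clock given the walk,
\[
Y^i_k=\E\Big[\frac{(-D_k/2)^i}{i!}\,\ind_{\zeta>k}\,\Big|\,\G_k\Big],
\qquad|Y_k^i|\le\ell^i .
\]
We measure their noise by
\[
v_k^i=\Var(Y^i_{k+1}\,|\,\G_k),\qquad I_i=\sum_{k<n}\E v_k^i .
\]

On $\{\zeta>k\}$, apply optional stopping to the martingale $h_m(W_t-S_k,t-k)$
between the times $T_k$ and
\[
\bar T=T_{k+1}\wedge(k+1+\ell)\wedge
\inf\big\{t\ge T_k:|W_t-S_k|>\sqrt\ell\,\big\}.
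\]
For $m\le p$ this martingale is bounded by $C\ell^{m/2}$ on $[T_k,\bar T]$. Its
initial value $h_m(0,D_k)$ is $(-D_k/2)^{m/2}/(m/2)!$ for even $m$, and $0$ for
odd $m$. On $\{\zeta>k+1\}$ we have $\bar T=T_{k+1}$, and by \eqref{eq:heat} the
final value is
\[
h_m(X_{k+1},1+D_{k+1})=\sum_{2i\le m}h_{m-2i}(X_{k+1},1)\,
\frac{(-D_{k+1}/2)^i}{i!}.
\]
Since $\G_k\subset\F_{T_k}$, conditioning on $\G_k$ gives
\begin{equation}\label{eq:moments}
\Big|\sum_{2i\le m}\E\big[h_{m-2i}(X_{k+1},1)\,Y^i_{k+1}\,\big|\,\G_k\big]
-\ind_{m\text{ even}}\,Y_k^{m/2}\Big|\le C\ell^{m/2}\,\pb[\zeta=k+1\,|\,\G_k].
\end{equation}
The step $X_{k+1}$ is independent of $\G_k$. So the Cauchy--Schwarz inequality
gives, for $1\le j\le p$,
\begin{equation}\label{eq:cov}
\Big|\E\big[h_j(X_{k+1},1)\,Y^i_{k+1}\,\big|\,\G_k\big]
-\E h_j(X,1)\cdot\E[Y^i_{k+1}\,|\,\G_k]\Big|\le C\sqrt{v_k^i}.
\end{equation}
Recall that $\E h_j(X,1)=0$ for $1\le j<p$.

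We first bound the noise from above. Let $0\le j\le r$, and let
$d^j_k=\E[Y^j_{k+1}|\G_k]-Y_k^j$ be the drift of $Y^j$. Since $2j<p$,
\eqref{eq:moments} with $m=2j$ and \eqref{eq:cov} yield
\[
|d_k^j|\le C\sum_{i<j}\sqrt{v_k^i}+C\ell^j\,\pb[\zeta=k+1\,|\,\G_k].
\]
On the other hand,
\[
\E(Y^j_{k+1})^2-\E(Y_k^j)^2=\E\big[v_k^j+2Y_k^jd_k^j+(d_k^j)^2\big]
\ge\E v_k^j-2\ell^j\,\E|d_k^j| .
\]
We sum over $k<n$ and use $\sum_{k<n}\E\sqrt{v_k^i}\le\sqrt{nI_i}$. This gives
\[
I_j\le C\ell^{2j}+C\ell^j\sum_{i<j}\sqrt{nI_i}.
\]
In terms of $x_j=\ell^{1-j}\sqrt{I_j/n}$, it follows that
$x_j^2\le C\ell^2/n+C\sum_{i<j}x_i$. Since $\ell^2/n\le1$, induction on $j$ shows
that
\begin{equation}\label{eq:cascade}
x_j\le C\,(\ell^2/n)^{2^{-j-1}},\qquad0\le j\le r .
\end{equation}

We now use the first non-Gaussian moment. Take $m=p$ in \eqref{eq:moments}, take
expectations, and sum over $k<n$. If $p$ is even, the terms containing $Y^{p/2}$
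telescope, and their sum is at most $\ell^{p/2}$ in absolute value. All other
terms have $i\le r$, and we apply \eqref{eq:cov} to them. Only $i=0$ has a
non-zero main part, and $\E Y^0_{k+1}=\pb[\zeta>k+1]$. Therefore
\[
|\E h_p(X,1)|\sum_{k<n}\pb[\zeta>k+1]\le C\sum_{i\le r}\sqrt{nI_i}+C\ell^{p/2}.
\]
Divide by $n$, and use \eqref{eq:cascade} and $p/2\le r+1$:
\[
\pb[\zeta>n]\le C\sum_{i\le r}\ell^{\,i-1}x_i+C\ell^{\,r-1}\frac{\ell^2}{n}
\le C\ell^{\,r-1}\Big(\frac{\ell^2}{n}\Big)^{2^{-r-1}} .
\]
This is the claim, because $1/\gamma=2+(r-1)2^{r+1}$.
\end{proof}

\begin{thm}\label{thm:clock}
Suppose that $\mu$ has all moments and is not Gaussian, and let $\gamma=\gamma_r$
be given by \eqref{eq:gamma}.
\begin{enumerate}[i)]
\item There is a minimal embedding of the walk such that, almost surely,
$T_n-n=O(n^{\gamma+\eps})$ for every $\eps>0$.
\item Every embedding of the walk satisfies
\begin{equation}\label{eq:inprob}
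\lim_{\eps\downarrow0}\ \limsup_{n\to\infty}\
\pb\Big[\max_{k\le n}|T_k-k|\le\eps n^\gamma\Big]=0 .
\end{equation}
Consequently $\limsup_n|T_n-n|/n^\gamma>0$ almost surely.
\end{enumerate}
\end{thm}

\begin{proof}
i) If $r=1$, repeat the basic step and apply the law of the iterated logarithm. If
$r\ge2$, then $\mu_3=0$ and $\mu_4=3$. So $\varphi\equiv1$ satisfies
\eqref{eq:assumption} with $e_\varphi=2$, and Theorem~\ref{thm:construction}
applies.

ii) Fix $\eps\in(0,1)$, and let $A_n$ be the event in \eqref{eq:inprob}. Take
$\ell=\eps^{1/2}n^\gamma$, with $n$ so large that $\eps n^\gamma\ge1$. Then
$1\le\ell\le\sqrt n$, and Lemma~\ref{lem:lower} gives
$\pb[\zeta>n]\le C\eps^{c}$ with $c=2^{-r-2}/\gamma$. Since $\mu$ has all moments,
the event $B_n=\{\max_{k\le n}|X_k|\le\sqrt\ell/2\}$ has probability tending to
one.

On $A_n\cap B_n\cap\{\zeta\le n\}$, the path moves a distance $\sqrt\ell$ from
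$S_{k-1}$ during some step $k\le n$. Let $T^*$ be the first time at which this
happens; it is a stopping time. That step lasts at most
$2\eps n^\gamma+1\le3\eps n^\gamma$, and it ends within $\sqrt\ell/2$ of
$S_{k-1}$. So $W$ moves by at least $\sqrt\ell/2$ during
$[T^*,T^*+3\eps n^\gamma]$. By the strong Markov property and Doob's inequality,
this has probability at most $12\eps n^\gamma/\ell=12\eps^{1/2}$. Thus
\[
\limsup_n\pb[A_n]\le C\eps^c+12\eps^{1/2},
\]
which proves \eqref{eq:inprob}. On $\{\limsup_n|D_n|/n^\gamma<\eps\}$ the event
$A_n$ occurs for all large $n$. The last assertion follows by Fatou's lemma.
\end{proof}

\section{Minimality and the rate of strong approximation}
\label{sec:minimality}

We now pass from the clock to the error $S_n-W_n$. The following example shows
that some restriction on the stopping times is needed here.

\begin{example}
Suppose that $\mu$ has an exponential moment. Apply the coupling of
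\citet{KMT75,KMT76} separately on each dyadic block of time. This gives a random
walk $S$ with $S_n-W_n=O((\log n)^2)$ a.s., such that $S_n$ is
$\F_{2n}$-measurable. Let $T_n$ be the first time after $T_{n-1}\vee2n$ at which
$W$ equals $S_n$. This solves \eqref{eq:SEP}, but only by waiting for a value that
has already been decided. The embedding is not minimal.
\end{example}

For minimal embeddings, a large deviation of the clock always shows in the error.

\begin{lem}\label{lem:transfer}
Suppose that $\mu$ has all moments, and let $0<2\eps<\gamma\le1/2$. For every
minimal embedding of the walk,
\[
\pb\Big[\max_{k\le n}|D_k|>n^{\gamma-\eps},\quad
\max_{k\le2n}|S_k-W_k|\le n^{\gamma/2-\eps}\Big]\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Put $\ell=\lfloor n^{\gamma-\eps}\rfloor$, $x=n^{\gamma/2-\eps}$,
$J=\lceil100x^2\rceil$ and $N=\lfloor\ell/J\rfloor$. Then $N$ is of order
$n^\eps$. Let $A=\{\max_{k\le2n}|S_k-W_k|\le x\}$. It suffices to show that
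$\pb[A,\,|D_k|>\ell]=o(1/n)$ uniformly in $k\le n$.

On $\{T_k<k-\ell\}$, the values $S_1,\dots,S_k$ are known at time $k-\ell$.
Consider the increments of $W$ over $N$ consecutive intervals of length $J$
starting at $k-\ell$. On $A$, each of them lies in an interval of length $4x$
which is known at time $k-\ell$. Since $4x/\sqrt{2\pi J}\le1/2$, we get
$\pb[A,\,D_k<-\ell]\le2^{-N}$.

On $\{T_k>k+\ell\}$, the increments $\xi_i=W_{k+iJ}-W_{k+(i-1)J}$, $i\le N$, are
known at time $T_k$. By minimality,
\[
M=\ind_{T_k>k+\ell}\sum_{i\le N}\sgn(\xi_i)\,\big(S_{k+iJ}-S_{k+(i-1)J}\big)
\]
is a martingale transform of $S$. Hence $\|M\|_m\le C_m\sqrt{NJ}$ by
\eqref{eq:burk}. On $A\cap\{D_k>\ell\}$,
\[
M\ge\sum_{i\le N}|\xi_i|-2xN\ge\sum_{i\le N}|\xi_i|-\tfrac15N\sqrt J .
\]
The $\xi_i$ are independent Gaussian variables with $\E|\xi_i|=\sqrt{2J/\pi}$. So
$\sum_i|\xi_i|\ge\frac12N\sqrt J$ outside an event of probability $e^{-cN}$.
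Therefore
\[
\pb[A,\,D_k>\ell]\le e^{-cN}+\pb\big[M\ge\tfrac3{10}N\sqrt J\,\big]
\le e^{-cN}+C_mN^{-m/2},
\]
and it remains to take $m$ large.
\end{proof}

\begin{thm}\label{thm:strong}
Suppose that $\mu$ has all moments and is not Gaussian, and let $\gamma_r$ be
given by \eqref{eq:gamma}. Every minimal embedding of the walk satisfies
\[
\limsup_{n\to\infty}\frac{\log|W_{T_n}-W_n|}{\log n}\ \ge\ \frac{\gamma_r}{2}
\ =\ \frac1{4+(r-1)2^{r+2}}\qquad\text{a.s.},
\]
and there is a minimal embedding for which equality holds almost surely.
\end{thm}

\begin{proof}
Let $\gamma=\gamma_r$ and $0<\eps<\gamma/2$. By \eqref{eq:inprob} and
Lemma~\ref{lem:transfer}, the probability of
$\{\max_{k\le2n}|S_k-W_k|\le n^{\gamma/2-\eps}\}$ tends to zero. Where the upper
limit in the theorem is less than $\gamma/2-\eps$, this event occurs for all large
$n$. This proves the inequality.

For the equality, take the embedding of Theorem~\ref{thm:clock}\,i). For each
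$a\in(0,1)$, the increments of $W$ over subintervals of $[0,2n]$ of length at most
$n^a$ are almost surely $O(n^{a/2}\sqrt{\log n})$, uniformly in the subinterval
\citep[Thm.\,1.2.1]{CR81}. Apply this with $a=\gamma+\eps$.
\end{proof}

\begin{example}
The distribution of the $N$-point Gauss--Hermite quadrature rule, $N\ge2$, has
$p=2N$ and so $r=N-1$. The case $N=2$ is the simple random walk, and $N=3$ is
\eqref{eq:threepoint}. Thus every exponent $\gamma_r/2$ occurs for a walk with
finitely many possible steps.
\end{example}

\begin{rmk}
Theorems~\ref{thm:clock} and~\ref{thm:strong} determine the optimal rates up to
factors $n^{o(1)}$; we do not identify these factors. The lower bounds hold in
every filtration, while the construction uses auxiliary randomisation.
\end{rmk}

\section{Embeddings of minimal variance}
\label{sec:variance}

When $r=1$ the exponent of the classical method cannot be improved, and the
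natural question concerns the constant. In this section we assume only that
$\mu_4<\infty$. Define $\alpha,\beta\ge0$ by
\[
\alpha^2=\E q(X)^2=\mu_4-\mu_3^2-1,\qquad
\beta^2=\tfrac23\mu_4-\tfrac49\mu_3^2 ,
\]
so that \eqref{eq:sigmastar} reads $\sigma_*^2=\mu_3^2/9+(\alpha-\beta)^2$. We
have $\alpha=0$ exactly when $\mu$ is supported on two points. We always have
$\beta>0$, because $\mu_4\ge\mu_3^2+1$.

For any embedding of the walk, put
\[
U_n=\sum_{k\le n}q(X_k),\qquad
V_n=\sum_{k\le n}\big(X_k^2-\tau_k-\tfrac23\mu_3X_k\big).
\]
Then
\begin{equation}\label{eq:decomp}
D_n=\tfrac13\mu_3S_n+U_n-V_n .
\end{equation}
The point of this decomposition is that the norms of the three terms do not depend
on the embedding.

\begin{lem}\label{lem:UV}
If $\E T_n^2<\infty$, then $\E U_n^2=n\alpha^2$, $\E V_n^2=n\beta^2$ and
\begin{equation}\label{eq:var}
\E D_n^2=\tfrac19\mu_3^2\,n+\E(U_n-V_n)^2 .
\end{equation}
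The hypothesis holds for every minimal embedding.
\end{lem}

\begin{proof}
The steps are independent, so $\E U_n^2=n\alpha^2$ and $\E[S_nU_n]=0$. For
$k\le n$ we have $\tau_k\in L^2$. By the Burkholder--Davis--Gundy inequality,
optional stopping then applies to $h_1,\dots,h_4$ on the $k$-th step. Thus $S$ and
$V$ are martingales in $\{\F_{T_k}\}$, and
\[
\E[X_k\tau_k]=\tfrac13\mu_3,\qquad
3\,\E(X_k^2-\tau_k)^2-2\mu_4=24\,\E h_4(X_k,\tau_k)=0 .
\]
It follows that the increments of $V$ have variance $\beta^2$ and are orthogonal
to those of $S$. Now \eqref{eq:var} follows from \eqref{eq:decomp}. For a minimal
embedding, the inequalities of Burkholder--Davis--Gundy and Doob give
$\E T_n^2\le C\,\E S_n^4<\infty$.
\end{proof}

The variance is therefore smallest when $V$ is a positive multiple of $U$. For
$\alpha>0$ this means that $T_n=\sum_{k\le n}\varphi_*(X_k)$, where
\begin{equation}\label{eq:phistar}
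\varphi_*(x)=1+\tfrac13\mu_3\,x+\Big(1-\frac\beta\alpha\Big)q(x).
\end{equation}
This identity is usually impossible for a single step. Section~\ref{sec:construction}
shows that it can nevertheless be achieved asymptotically.

\begin{thm}\label{thm:variance}
Suppose that $\mu_4<\infty$, and let $\sigma_*^2$ be given by
\eqref{eq:sigmastar}.
\begin{enumerate}[i)]
\item Every embedding of the walk satisfies $\E(T_n-n)^2\ge n\sigma_*^2$ for all
$n$.
\item There is a minimal embedding with $\E(T_n-n)^2/n\to\sigma_*^2$.
\item If $\mu$ has all moments and $\alpha>0$, the embedding in ii) can be chosen
so that $T_n=\sum_{k\le n}\varphi_*(X_k)+O(n^{1/10+\eps})$ a.s.\ for every
$\eps>0$.
\end{enumerate}
\end{thm}

\begin{proof}
For i) we may assume that $\E T_n^2<\infty$. Lemma~\ref{lem:UV} and the triangle
inequality then give
\begin{equation}\label{eq:twosided}
n\sigma_*^2\le\E D_n^2\le n\big(\tfrac19\mu_3^2+(\alpha+\beta)^2\big).
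\end{equation}
If $\alpha=0$ the two bounds coincide, so repeating the basic step proves ii) in
that case.

\emph{The case where $\mu$ has all moments and $\alpha>0$.} We have
\[
X^2-\varphi_*(X)=\tfrac23\mu_3X+\frac\beta\alpha\,q(X).
\]
This variable has mean $0$, covariance $\frac23\mu_3$ with $X$, and second moment
$\frac49\mu_3^2+\beta^2=\frac23\mu_4$. These three facts say that
$\E h_m(X,\varphi_*(X))=0$ for $m=2,3,4$, and the case $m=1$ is trivial. Moreover
$e_{\varphi_*}=\alpha\beta\ne0$. So Theorem~\ref{thm:construction} applies with
$r=2$, and gives a minimal embedding with the almost sure estimate in iii).

Put $\xi_n=\beta U_n/(\alpha\sqrt n)$ and $\xi_n'=V_n/\sqrt n$. By
\eqref{eq:decomp},
\[
\xi_n-\xi_n'=n^{-1/2}\Big(T_n-\sum\nolimits_{k\le n}\varphi_*(X_k)\Big)
\longrightarrow0\quad\text{a.s.}
\]
Both $\xi_n^2$ and $(\xi_n')^2$ have mean $\beta^2$. The sequence $\xi_n^2$ is
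uniformly integrable by the central limit theorem. Therefore
\[
\E\big|\xi_n^2-(\xi_n')^2\big|=2\,\E\big(\xi_n^2-(\xi_n')^2\big)^+
\longrightarrow0 .
\]
So $(\xi_n')^2$ is uniformly integrable too, and $\xi_n-\xi_n'\to0$ in $L^2$. By
\eqref{eq:var}, $\E D_n^2/n\to\sigma_*^2$. This proves iii), and ii) in the
present case.

\emph{The general case.} For the basic step and a large number $R$, let
$J=\ind\{Z^-+Z^+\le R\}$. Let $\mu'$ be the distribution of $X$ given $J=1$, and
let $v$ be its variance. Then $\mu'$ is centred and has bounded support. As
$R\to\infty$, its first four moments converge to those of $\mu$. By the cases
already treated and Brownian scaling, the $\mu'$-walk has an interval scheme whose
clock $T'$ satisfies
\[
\E(T'_k-kv)^2/k\longrightarrow\sigma_R^2\quad(k\to\infty),\qquad
\text{where }\sigma_R^2\to\sigma_*^2\quad(R\to\infty).
\]
Take basic steps $(Z_k,\widehat X_k,\widehat\tau_k)$ which are independent of each
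other and of this scheme, with indicators $J_k$. Keep the $k$-th step if $J_k=0$.
If $J_k=1$, replace it by the next unused step of the $\mu'$-scheme. The result is
an interval scheme with independent steps of distribution $\mu$. With
$N_n=\sum_{k\le n}J_k$, its clock satisfies
\[
D_n=\big(T'_{N_n}-vN_n\big)
+\sum_{k\le n}\big[(v-1)J_k+(\widehat\tau_k-1)(1-J_k)\big].
\]
Since $N_n\le n$ is independent of $T'$, the first term has second moment at most
$(\sigma_R^2+o(1))\,n$. The summands of the second term are independent and
centred. Their variance is at most $(v-1)^2+\E[(\tau-1)^2;J=0]$, which tends to
zero as $R\to\infty$.

Hence for each $j\ge1$ there is an interval scheme with some number $n_j$ of
independent steps of distribution $\mu$, such that
$\E D_{n_j}^2\le(\sigma_*^2+1/j)\,n_j$. For $j=1,2,\dots$ in turn, concatenate
$j\,n_{j+1}$ independent copies of the $j$-th scheme. The errors of the blocks are
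independent and centred, so their variances add. The block containing the $n$-th
step has length $o(n)$, and it contributes $o(n)$ by \eqref{eq:twosided}. Thus
$\limsup_n\E D_n^2/n\le\sigma_*^2$, and ii) follows from i).
\end{proof}

\begin{rmk}
Repeating Root's stopping time $\tau_R$ gives $\E D_n^2=n\Var\tau_R$. Suppose that
$\mu$ is not supported on two points. By the equality case of the triangle
inequality in \eqref{eq:twosided} with $n=1$, we have $\Var\tau_R=\sigma_*^2$ only
if $\tau_R=\varphi_*(W_{\tau_R})$ a.s., that is, only if the stopped path lies on
the parabola (or line) $t=\varphi_*(x)$. In every other case the embedding of
Theorem~\ref{thm:variance} is strictly better than Root's. Finally, $\sigma_*=0$
if and only if $\mu_3=0$ and $\mu_4=3$, whereas $\Var\tau_R=0$ only for the
Gaussian distribution.
\end{rmk}

\end{document}
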